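\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cM}{{\mathcal M}}
\newcommand{\bM}{\overline{\mathcal M}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\bS}{\bar S}
\newcommand{\WP}{d_{\rm WP}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\arcsinh}{arcsinh}

\begin{document}

\title{The Weil--Petersson diameter of moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Weil--Petersson diameter of the moduli space of closed Riemann surfaces of genus $g$ has order $\sqrt g\log g$, which closes a gap left by Cavendish and Parlier. More generally, we determine the diameter up to absolute constants for every genus and every number of punctures, labelled or not. We also show that the distance between two random closed surfaces has the order of the diameter.
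\end{abstract}

\maketitle

\section{Introduction}

When a structure is modelled by graphs of bounded degree on $d$ vertices, the number of models may grow like a power of $d!$. Making a bounded choice at each vertex, on the other hand, produces only exponentially many possibilities. The growth rate on the scale $d\log d$ is therefore insensitive to the details of the modelling. This is the idea behind the sofic dimension of Dykema, Kerr, and Pichot \cite{DKP}, who count approximations of a measured groupoid by partial permutations. A model for one generating set can be rewritten locally as a model for another, and so the count yields an invariant \cite[Thm.\ 2.11]{DKP}.

Here we use the same idea to measure distances. Let $\cM_{g,n}$ be the moduli space of hyperbolic surfaces of genus $g$ with $n$ labelled cusps, let $\cM_{g,[n]}$ be the quotient in which the labels are forgotten, and put $\cM_g=\cM_{g,0}$. The Weil--Petersson completion of $\cM_{g,n}$ is the Deligne--Mumford compactification \cite{Mas}, so these spaces have finite diameter. Cavendish and Parlier \cite{CP} proved that the diameter of $\cM_{g,[n]}$ grows like $\sqrt n$ when $g$ is fixed. For growing genus they obtained
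\[
c\sqrt g\le \diam\cM_g\le C\sqrt g\log g .
\]
To our knowledge the problem of finding the true order of growth has remained open.

Several neighbouring questions have been answered. Rafi and Tao \cite{RT} showed that the thick part of $\cM_g$ has Teichm\"uller diameter of order $\log g$. Disarlo and Parlier \cite{DP} showed that the modular flip graph of a once-marked surface has diameter of order $g\log g$, using the encoding method of Sleator, Tarjan, and Thurston \cite{STT}. Counting on the factorial scale also underlies the work of Guth, Parlier, and Young on pants decompositions \cite{GPY} and that of Fletcher, Kahn, and Markovic on coverings of the thick part \cite{FKM}. None of this gives the missing lower bound. The Teichm\"uller metric bounds the Weil--Petersson metric only from above, and the constants in Brock's combinatorial model \cite{Bro} depend on the genus. Volume comparison does not apply directly either, because the Ricci curvature is not bounded below.

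We model a hyperbolic surface by the nerve of a cover, after a conformal change that makes its thin parts bounded. Along a path in moduli space a member of the cover has to be replaced only when a definite amount of deformation has occurred near it. The models therefore see the $L^1$ norm of the velocity, which in genus $g$ is at most $C\sqrt g$ times its Weil--Petersson norm. It follows that a ball of radius $R\geq \sqrt g$ accounts for at most $e^{C\sqrt gR}$ models, whereas the whole space requires $e^{cg\log g}$.

Section~\ref{S-models} introduces the models and shows that a change of cover costs only an exponential factor (Proposition~\ref{P-change}). The counting lemma used there is a form of the theorem of \cite{STT}. In Section~\ref{S-paths} we follow a model along a path and prove the basic estimate, Theorem~\ref{T-growth}. Section~\ref{S-labelled} contains the main result, Theorem~\ref{T-labelled}, according to which
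\[
\diam\cM_{g,n}\asymp\sqrt{g+n}\,\log(g+n),
\]
and in particular $\diam\cM_g\asymp\sqrt g\log g$. In Section~\ref{S-unlabelled} we prove Theorem~\ref{T-unlabelled}, which gives
\[
\diam\cM_{g,[n]}\asymp\sqrt g\,\log(g+1)+\sqrt n .
\]
The upper bounds follow the strategy of \cite{CP} and use the sorting theorem of \cite{RT}. We include their proofs in order to have constants independent of both $g$ and $n$. Finally, in Section~\ref{S-random} we bound the volume of the thick part of a ball. We deduce that two independent random surfaces of genus $g$ are at distance of order $\sqrt g\log g$ with probability tending to one (Corollary~\ref{C-random}).

The letters $c$ and $C$ denote positive absolute constants which may change from line to line, and $C(\cdot)$ depends only on its arguments. We write $a\asymp b$ if $cb\le a\le Cb$.

\section{Finite models for hyperbolic surfaces}\label{S-models}

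Let $\bS$ be a closed connected oriented surface of genus $g$ and let $S=\bS\setminus\{p_1,\dots,p_n\}$. We assume that $3g-3+n\ge1$ and write $N=2g-2+n$. A \emph{hyperbolic surface} $X$ is $S$ together with a complete hyperbolic metric of finite area. The area is then $2\pi N$. We write $ds$ for the length element and $D(x,r)$ for the closed hyperbolic ball. Area always means hyperbolic area.

Set
\[
\rho(x)=\min\{1,\sinh\inj(x)\},
\]
where $\inj$ is the injectivity radius. By the collar theorem \cite[Ch.\ 4]{Bus}, each component of $\{\rho<1\}$ is of one of the following two kinds:
\begin{enumerate}
\item a collar about a simple closed geodesic of length $\ell<2\arcsinh1$, on which $\rho=\sinh(\ell/2)\cosh r$, where $r$ is the distance to the geodesic;
\item a cusp region bounded by a horocycle of length $2$, on which $\rho=e^{-r}$, where $r$ is the distance to the horocycle.
\end{enumerate}
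We call these the \emph{thin components}. Each has area at most $4$. The formulas show that $\log\rho$ is $1$-Lipschitz for the hyperbolic metric.

Let $\delta$ be the length metric with element $\rho\,ds$. It is dominated by the hyperbolic distance. Its completion adds one point at each cusp, so we regard $(\bS,\delta)$ as a compact geodesic space, with closed balls $B(x,r)$. The function $\rho$, extended by zero at the punctures, is $1$-Lipschitz for $\delta$. In particular distinct punctures are at distance at least $2$.

\begin{lemma}\label{L-geometry}
For $0<r\le1$ and $R>0$, every ball $B(x,r)$ has area at least $cr^2$ and every ball $B(x,R)$ has area at most $C(R)$. Consequently an $r$-separated subset of $(\bS,\delta)$ has at most $C(r)N$ points, and at most $C(r,R)$ of them lie in any one ball of radius $R$.
\end{lemma}

\begin{proof}
There is a point $y$ with $\delta(x,y)\le r/2$ and $\rho(y)\ge r/2$. Indeed, if $\rho(x)<r/2$ then we move straight away from the core geodesic or the puncture until $\rho=r/2$, and by (1) and (2) this path has $\delta$-length at most $r/2$. The open hyperbolic disc of radius $\arcsinh(r/2)$ about $y$ is embedded and lies in $B(x,r)$, which gives the lower bound.

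A ball of radius less than $e^{-2}$ about $x$ lies in $D(x,1)$ if $\rho(x)\ge e^{-1}$, and otherwise it lies in a single thin component, with its puncture added. In both cases its area is at most $4$. Put $a=e^{-2}/3$. By comparing areas we see that every ball of radius $2a$ is covered by $C$ balls of radius $a$. Since the space is geodesic, it follows by induction that every ball of radius $ka$ is covered by $C^k$ balls of radius $a$. This gives the upper bound. The last assertion follows by packing.
\end{proof}

By a \emph{marked graph} we mean a finite simple graph with $n$ distinguished vertices $p_1,\dots,p_n$. Isomorphisms are required to fix these vertices, and marked graphs are always counted up to isomorphism.

\begin{definition}
A \emph{$K$-cover} of $X$ is a finite indexed family $\cU$ of nonempty closed sets covering $\bS$ such that each member has $\delta$-diameter at most $K$ and each ball $B(x,1)$ meets at most $K$ members. Its \emph{nerve} is the marked graph whose vertices are the members of $\cU$ and the punctures, in which two members are adjacent if they intersect and a puncture is adjacent to the members containing it. The nerve of a $K$-cover is called a \emph{$K$-model} for $X$.
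\end{definition}

By Lemma~\ref{L-geometry} a $K$-model has at most $C(K)N$ vertices, each of degree at most $C(K)$.

\begin{definition}
Let $G$ be a marked graph with degrees at most $K$, and let $w$ be an unmarked vertex of positive degree. Suppose that the neighbours of $w$ lie in a set $A$ of at most $K$ vertices which spans a connected subgraph of $G-w$. Then the passage from $G-w$ to $G$ and the passage from $G$ to $G-w$ are called \emph{$K$-moves}, with \emph{support} $A\cup\{w\}$.
\end{definition}

The point of the next lemma is that the location of a move need not be recorded. The argument is that of \cite{STT}.

\begin{lemma}\label{L-count}
At most $C(K)^{k+m}$ marked graphs can be obtained from a given marked graph on $k$ vertices by at most $m$ $K$-moves.
\end{lemma}

\begin{proof}
Give the edge ends at each vertex distinct numbers between $1$ and $K$. For the initial graph we fix such a numbering once and for all, and an edge created later is numbered when it is created. A move reads and changes only edges with both ends in its support. Thus moves with disjoint supports commute. Moreover, seen from any existing vertex of its support, a move has one of $C(K)$ descriptions in terms of the edge numbers.

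Consider a sequence of at most $m$ moves, in which each added vertex is regarded as new. We will carry them out in a different order. Call an unperformed move \emph{ready} if all the earlier moves whose supports meet its own have been performed. Ready moves have pairwise disjoint supports, and the final graph is the same for every order in which only ready moves are performed.

Put the $k$ initial vertices on a stack in a fixed order, and repeat the following until the stack is empty. Remove the top vertex $v$. If $v$ lies in the support of a ready move, record the description of that move as seen from $v$, perform it, and put the surviving vertices of its support on the stack in an order determined by the description. Otherwise record a blank.

All the moves get performed. If not, the earliest unperformed move is ready at the end. It was either ready from the start or was made ready by a move whose support meets its own. In both cases a vertex of its support was on the stack at that moment, and the move would have been performed when this vertex was removed.

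The record is a word of length at most $k+(K+1)m$ in an alphabet of size $C(K)$. From it one can replay the procedure and recover the final graph.
\end{proof}

\begin{lemma}\label{L-one set}
If $\cU$ and $\cU\cup\{W\}$ are $K$-covers of $X$, then their nerves differ by a $C(K)$-move.
\end{lemma}

\begin{proof}
Take a ball $B$ of radius $K$ containing $W$. Let $A$ consist of the members of $\cU$ which meet $B$ and the punctures in $B$. Then $A$ contains all the neighbours of $W$, of which there is at least one, and $|A|\le C(K)$ by Lemma~\ref{L-geometry}. Since $B$ is connected and $\cU$ is a finite closed cover, $A$ spans a connected subgraph of the nerve of $\cU$.
\end{proof}

The following plays the role that independence of the generating set plays in \cite{DKP}.

\begin{proposition}\label{P-change}
Let $G$ be a marked graph. The surfaces which have $G$ as a $K$-model have between them at most $C(K)^N$ $K$-models.
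\end{proposition}

\begin{proof}
Let $\cU$ and $\cV$ be $K$-covers of the same surface. Add the members of $\cV$ to $\cU$ one at a time, and then remove the members of $\cU$ one at a time. This takes at most $C(K)N$ steps, and all the intermediate families are $2K$-covers. Now apply Lemmas~\ref{L-one set} and~\ref{L-count}.
\end{proof}

\section{Weil--Petersson paths}\label{S-paths}

A tangent vector to Teichm\"uller space at $X$ is represented by a unique harmonic Beltrami differential $\mu=\bar q/h$, where $q$ is an integrable holomorphic quadratic differential and $h$ is the hyperbolic metric. The function $|\mu|$ is bounded, and the Weil--Petersson norm is given by $\|\mu\|^2=\int_X|\mu|^2\,dA$. We write $\WP$ for the resulting distance on moduli space, and set
\[
M(x)=\sup_{D(x,1)}|\mu|,\qquad \nu(E)=\int_E|\mu|\,dA .
\]
By the Cauchy--Schwarz inequality,
\[
\nu(S)\le\sqrt{2\pi N}\,\|\mu\| .\tag{$\ast$}
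\]

\begin{lemma}\label{L-mean}
For every $x\in S$ we have $\rho(x)M(x)\le C\nu(D(x,2))$.
\end{lemma}

\begin{proof}
Let $\tilde D$ be the disc of radius $2$ about a lift of $x$ to the hyperbolic plane. The mean value inequality for holomorphic functions gives $M(x)\le C\int_{\tilde D}|\mu|\,dA$. It therefore suffices to show that the projection $\tilde D\to D(x,2)$ is at most $C/\rho(x)$ to one.

If $\rho(x)\ge e^{-2}$ then $\rho\ge e^{-4}$ on $D(x,2)$, so the points of a fibre are uniformly separated and the claim follows. Otherwise $D(x,2)$ lies in a thin component. Any two points of a fibre in $\tilde D$ then have the form $y$ and $\gamma^ky$, where $\gamma$ generates the fundamental group of that component. Writing $d$ for the distance in the hyperbolic plane, we have
\[
\sinh2\ge\sinh\tfrac12d(y,\gamma^ky)\ge|k|\sinh\tfrac12d(y,\gamma y)\ge|k|e^{-2}\rho(x),
\]
and so $|k|\le C/\rho(x)$.
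\end{proof}

Now let $X_t$, $0\le t\le1$, be a smooth path in Teichm\"uller space, with velocity $\mu_t$. We use its standard horizontal lift (see \cite{Ahl,Tro,WolBook}). The differentials $\mu_t$ are uniformly bounded and integrate to a family of quasiconformal diffeomorphisms $X_0\to X_t$. By pulling back we obtain a smooth family of hyperbolic metrics $h_t$ on $S$. By Ahlfors' lemma a harmonic Beltrami differential does not change the hyperbolic area element to first order, so that for every nonzero tangent vector $v$ at $x\in S$ we have
\[
\big|\partial_t\log|v|_{h_t}\big|\le|\mu_t|(x).\tag{$\ast\ast$}
\]
A subscript $t$ will indicate objects associated with $h_t$ and $\mu_t$.

Bounds for the variation of the injectivity radius along such families appear in the work of Rupflin and Topping \cite{RupTop} and of Wu \cite{Wu}. What we need is a bound for the variation of $\delta_t$ that involves only the nearby mass of $\nu_t$.

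\begin{lemma}\label{L-variation}
There is an absolute constant $C_0$ such that, for all $x,y\in\bS$, the function $t\mapsto\delta_t(x,y)$ is Lipschitz and satisfies
\[
|\partial_t\delta_t(x,y)|\le C_0\,\nu_t\big(B_t(x,\delta_t(x,y)+2)\big)
\]
for almost every $t$.
\end{lemma}

\begin{proof}
For a nonzero tangent vector $v$ at $z\in S$ put $\lambda_t(v)=\rho_t(z)|v|_{h_t}$. Note that $\log\min\{1,\sinh u\}$ is a $2$-Lipschitz function of $\log u$. Since the $\mu_t$ are uniformly bounded, ($\ast\ast$) shows that $\log\lambda_t(v)$ is Lipschitz in $t$, uniformly in $v$. This gives the first assertion. We claim that moreover
\[
\limsup_{t'\to t}\frac{|\log\lambda_{t'}(v)-\log\lambda_t(v)|}{|t'-t|}\le3M_t(z).
\]
The factor $|v|_{h_t}$ contributes at most $M_t(z)$. If $\sinh\inj_t(z)>1$ then $\rho_{t'}(z)=1$ for $t'$ near $t$. Otherwise, since $\arcsinh1<1$, the shortest essential $h_{t'}$-loop at $z$ lies in $D_t(z,1)$ for all $t'$ near $t$. By ($\ast\ast$) we then have $|\log\inj_{t'}(z)-\log\inj_t(z)|\le(M_t(z)+o(1))|t'-t|$, and the claim follows.

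Fix $t\in(0,1)$ at which $\delta_t(x,y)$ is differentiable, and let $\alpha$ be a shortest $\delta_t$-path from $x$ to $y$. By the claim and dominated convergence,
\[
\delta_{t'}(x,y)\le\int_\alpha\lambda_{t'}\le\delta_t(x,y)+|t'-t|\Big(3\int_\alpha\rho_tM_t\,ds+o(1)\Big).
\]
We let $t'$ tend to $t$ from either side and use Lemma~\ref{L-mean} and Fubini's theorem to obtain
\[
|\partial_t\delta_t(x,y)|\le3\int_\alpha\rho_tM_t\,ds\le C\int_SL(z)\,d\nu_t(z),
\]
where $L(z)$ is the hyperbolic length of $\alpha\cap D_t(z,2)$.

The function $L$ vanishes outside $B_t(x,\delta_t(x,y)+2)$, so it remains to bound it. On $D_t(z,2)$ the function $\rho_t$ lies between $e^{-2}\rho_t(z)$ and $e^2\rho_t(z)$. The first and last points of $\alpha$ in this ball are therefore at $\delta_t$-distance at most $4e^2\rho_t(z)$. As $\alpha$ is a shortest path, it follows that $L(z)\le4e^4$.
\end{proof}

\begin{theorem}\label{T-growth}
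There is an absolute constant $K_0$ with the following property. For every $X\in\cM_{g,n}$ and $R>0$ there is a collection of at most $\exp(C(N+\sqrt NR))$ marked graphs which contains a $K_0$-model for every $Y$ with $\WP(X,Y)<R$.
\end{theorem}

\begin{proof}
Fix a metric $h_0$ representing $X$, and a cover of $\bS$ by balls $B_0(v,1)$ whose centres are more than $1$ apart. Given $Y$, take a smooth path of length less than $R$ from $X$ to $Y$, with horizontal lift $h_t$. We will carry the cover along this path.

At each time the cover will consist of sets $U=B_b(v,1)$, where the \emph{birth time} $b$ depends on the member. Such a set is kept fixed as a subset of $\bS$. It \emph{expires} at the first time $b'$, if there is one, at which
\[
C_0\int_b^{b'}\nu_t(B_t(v,4))\,dt=\frac14 .
\]
By Lemma~\ref{L-variation}, for every $y$ the quantity $\min\{\delta_t(v,y),2\}$ changes by at most $1/4$ during the life of $U$. Hence throughout this time, endpoints included,
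\[
B_t(v,1/2)\subseteq U\subseteq B_t(v,2).\tag{$\dagger$}
\]

When $U$ expires at time $t$ we replace it as follows. As long as some point $w$ is not covered by the members other than $U$, we add $B_t(w,1)$ as a new member. This stops by compactness, since the new centres are more than $1$ apart. Then we remove $U$. Simultaneous expirations are handled one after another.

Outside of these replacements, given two current members, the centre of the one added later does not lie in the other. By ($\dagger$) the current centres are thus $1/2$-separated for $\delta_t$. It follows from Lemma~\ref{L-geometry} and ($\dagger$) that the current family is a $K_0$-cover for $h_t$, with $K_0$ absolute. The same holds for the families that occur during a replacement, since they are contained in the family after the replacement together with $U$.

Lemma~\ref{L-geometry} also shows that each point lies in at most $C$ of the balls $B_t(v,4)$ about the current centres. If $k$ members have expired, then by adding up the equations defining their expiration times and using ($\ast$) we get
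\[
\frac k{4C_0}\le C\int_0^1\nu_t(S)\,dt\le C\sqrt NR .
\]
So the procedure reaches time $1$ after at most $C\sqrt NR$ removals. The final cover has at most $CN$ members, and hence the number of additions is at most $C(N+\sqrt NR)$.

The nerve changes only when a set is added or removed, and by Lemma~\ref{L-one set} it then changes by a $C$-move. The initial nerve does not depend on $Y$ and has at most $CN$ vertices, while the final nerve is a $K_0$-model for $Y$. The theorem now follows from Lemma~\ref{L-count}.
\end{proof}

Together with Proposition~\ref{P-change} this gives the following.

\begin{corollary}\label{C-growth}
For every $K$, the surfaces at distance less than $R$ from a given point of $\cM_{g,n}$ have between them at most $C(K)^Ne^{C\sqrt NR}$ $K$-models.
\end{corollary}

\section{Closed surfaces and labelled punctures}\label{S-labelled}

The completion $\bM_{g,n}$ has the same diameter as $\cM_{g,n}$. It is a union of strata of noded surfaces, and each stratum carries the product of the Weil--Petersson metrics of the pieces \cite{Mas}. A \emph{multicurve} is a union of disjoint simple closed geodesics. We will use the following estimate of Wolpert \cite[Sect.\ 4]{Wol}:
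\begin{enumerate}
\item[(W)] if $X$ has a multicurve of total length $\ell$, then $X$ is within distance $C\sqrt\ell$ of the stratum in which this multicurve is pinched.
\end{enumerate}
Applied to each piece, it holds equally for noded $X$.

A \emph{pants graph} of type $(g,n)$ is a connected trivalent graph with $N$ vertices and $n$ labelled legs, loops and multiple edges being allowed. Each pants graph $\Lambda$ determines a maximally noded surface $Z_\Lambda\in\bM_{g,n}$. We also choose a surface $X_\Lambda\in\cM_{g,n}$ having a pants decomposition with graph $\Lambda$ and all cuffs of length $1/2$. By (W) we have $\WP(X_\Lambda,Z_\Lambda)\le C\sqrt N$.

We treat the upper bound first.

\begin{lemma}\label{L-halving}
If $N\ge2$ then $X$ has a multicurve of length at most $CN$ whose complementary pieces all satisfy $|\chi|\le\lceil N/2\rceil$.
\end{lemma}

\begin{proof}
Let $W\subset S$ be a compact subsurface. Consider the maximal discs in $\bS$ which contain at most one puncture and are bounded by a component of $\partial W$. Absorb each of them into whichever of $W$ and its complement lies just outside it, and call the resulting subsurface of $S$ by the name $\hat W$. Put $a(W)=-\chi(\hat W)$. If $W'$ is obtained from $W$ by thickening it and attaching one handle, then $W'\setminus W$ consists of annuli and one disc or pair of pants. We obtain $\hat W'\setminus\hat W$ from these by discarding some components and capping some boundary circles with discs or punctured discs. Hence $a(W')\le a(W)+1$.

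Cover $\{\rho=1\}$ by the interiors of at most $CN$ hyperbolic discs of radius about $1/2$, centred at points of injectivity radius at least $3/4$. Grow these discs from their centres, one after another. For generic centres and radii this gives an increasing family of subsurfaces $W$ whose isotopy class changes by one handle at a time, and $\partial W$ always has length at most $CN$. At the start $a(W)=0$. At the end the complement of $W$ lies in the thin components, and so $a(W)=N$. At some stage we therefore have $a(W)=\lfloor N/2\rfloor$, and the geodesics homotopic to the components of $\partial\hat W$ form the desired multicurve.
\end{proof}

\begin{lemma}\label{L-pinch}
Suppose that the pieces of $Y\in\bM_{g,n}$ other than thrice-punctured spheres have total Euler characteristic $-N'$. Then $\WP(Y,Z_\Lambda)\le C\sqrt{N'}\log(N'+1)$ for some $\Lambda$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{L-halving} to all pieces with $|\chi|\ge2$ and pinch the resulting multicurve. By (W) this moves us a distance at most $C\sqrt{N'}$. After at most $C\log(N'+1)$ repetitions all the pieces have $|\chi|=1$. Each once-punctured torus among them has a simple closed geodesic of length at most $C$, and we pinch these in one more step.
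\end{proof}

A \emph{Whitehead move} on an edge with distinct endpoints contracts that edge and expands the resulting four-valent vertex in another way. A \emph{round} consists of Whitehead moves on pairwise disjoint edges. If $\Lambda$ and $\Lambda'$ differ by a round of $k$ moves, then $Z_\Lambda$ and $Z_{\Lambda'}$ lie in the image of a product of $k$ copies of $\bM_{0,4}$, and so
\[
\WP(Z_\Lambda,Z_{\Lambda'})\le C\sqrt k .\tag{$\ddagger$}
\]
The sorting theorem of Rafi and Tao \cite{RT} states that any two trivalent trees with the same $m$ labelled leaves are related by at most $C\log m$ rounds. By cutting $g$ edges and labelling the new legs in pairs, we deduce that any two pants graphs of type $(g,n)$ are related by at most $C\log(g+n)$ rounds. In view of Lemma~\ref{L-pinch} and ($\ddagger$) this proves the following.

\begin{lemma}\label{L-upper}
$\diam\cM_{g,n}\le C\sqrt{g+n}\,\log(g+n)$.
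\end{lemma}

For the reverse inequality we compare the number of maximally noded surfaces in a ball with their total number.

\begin{proposition}\label{P-cusps}
A ball of radius $R$ in $\bM_{g,n}$ contains at most $\exp(C(N+\sqrt NR))$ of the points $Z_\Lambda$.
\end{proposition}

\begin{proof}
The corresponding surfaces $X_\Lambda$ lie within distance $R+C\sqrt N$ of a point of $\cM_{g,n}$. The pairs of pants in $X_\Lambda$ belong to finitely many isometry types, and a cusp region has $\delta$-diameter at most $2$. So their closures in $\bS$ have bounded $\delta$-diameter. Each has area $2\pi$, and hence by Lemma~\ref{L-geometry} they form a $K$-cover with $K$ absolute.

The nerve of this cover is obtained from $\Lambda$ by deleting loops, merging multiple edges, and ending each leg at its puncture. It determines $\Lambda$ up to $C^N$ possibilities, so the result follows from Corollary~\ref{C-growth}.
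\end{proof}

\begin{lemma}\label{L-graphs}
The number of pants graphs of type $(g,n)$ is at least $C^{-N}(g+n)!$. If $n=0$ then it is at most $C^gg^g$.
\end{lemma}

\begin{proof}
A trivalent tree $T$ with $N$ vertices has $2g+n$ free half-edges. There are $(2g+n)!/(2^gg!)$ ways to label $n$ of them and join the rest in pairs, and each way produces a pants graph. A given pants graph arises from $T$ in at most $6N2^N$ ways, since this bounds the number of embeddings of $T$ and its half-edges into the graph. As $(2g+n)!/g!\ge(g+n)!$, we get the lower bound. The upper bound holds because every pants graph has a spanning tree and there are at most $C^N$ choices of $T$.
\end{proof}

\begin{theorem}\label{T-labelled}
For all $g$ and $n$ with $3g-3+n\ge1$,
\[
\diam\cM_{g,n}\asymp\sqrt{g+n}\,\log(g+n).
\]
In particular $\diam\cM_g\asymp\sqrt g\log g$ for $g\ge2$.
\end{theorem}

\begin{proof}
The upper bound is Lemma~\ref{L-upper}. Proposition~\ref{P-cusps} and Lemma~\ref{L-graphs} give
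\[
\log\big((g+n)!\big)\le C\big(N+\sqrt N\diam\cM_{g,n}\big).
\]
Since $N\le2(g+n)$, the lower bound follows when $g+n$ is large. In the finitely many remaining cases the diameter is positive.
\end{proof}

\begin{remark}
The exponent in Proposition~\ref{P-cusps} has the optimal order for $C\sqrt N\le R\le\sqrt N\log N$. Indeed, let $b(t)$ be the largest number of pants graphs that can be reached from a single one in at most $t$ rounds. By the sorting theorem, $b(t)^{\lceil C(\log N)/t\rceil}$ is at least the number of all pants graphs. Thus $b(t)\ge e^{cNt}$ for large $N$ and $1\le t\le\log N$, and by ($\ddagger$) these graphs give points in a ball of radius $C\sqrt Nt$.
\end{remark}

\section{Unlabelled punctures}\label{S-unlabelled}

Without labels the punctures no longer contribute a factorial to the number of pants graphs. Correspondingly we can remove the logarithm from their contribution to the upper bound.

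\begin{lemma}\label{L-short}
If $n\ge g$ then $X$ has a multicurve with at least $cN$ components and total length at most $CN$.
\end{lemma}

\begin{proof}
For bounded $N$ this follows from Bers' theorem \cite[Ch.\ 5]{Bus}, so we may assume that $N$ is large. Note that $n\ge N/3$. Let $R\ge1$ be a large absolute constant. By Lemma~\ref{L-geometry} no ball $B(x,R)$ is all of $\bS$. Every such ball therefore contains a shortest path of length $R$, and so has area at least $cR$. Hence at most $2\pi N/(cR)\le n/2$ punctures are at distance greater than $2R$ from all the others.

Let $p$ be one of the remaining punctures, and take a shortest path of $\delta$-length at most $2R$ from $p$ to another puncture. Consider the arc from its last exit from the component of $\{\rho\le1/2\}$ containing $p$ to its next point in $\{\rho\le1/2\}$. This arc has hyperbolic length at most $4R$. If it ends in a collar, let $\gamma_p$ be the core of that collar. Otherwise it joins two cusp neighbourhoods, each bounded by a horocycle of length $1$, and we let $\gamma_p$ be the boundary of a small neighbourhood of their union with the arc. In both cases $\gamma_p$ is an essential nonperipheral simple closed curve of hyperbolic length at most $C$ which lies in $B(p,C)$.

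By Lemma~\ref{L-geometry} we can select $cN$ of these curves which are pairwise disjoint, and we may assume that they all come from the same one of the two cases. They are then pairwise nonisotopic, and their geodesic representatives form the required multicurve.
\end{proof}

\begin{lemma}\label{L-unlabelled upper}
$\diam\cM_{g,[n]}\le C(\sqrt g\log(g+1)+\sqrt n)$.
\end{lemma}

\begin{proof}
We first move a given point to a maximally noded one. Suppose that a noded surface has pieces of types $(g_i,n_i)$ other than $(0,3)$, and put $\xi=\sum_i(3g_i-3+n_i)$. Each summand lies between $1/2$ and $3/2$ times the value of $|\chi|$ for that piece. The pieces with $n_i<g_i$ contribute at most $4g$ to $\xi$. Thus if $\xi>8g$, then Lemma~\ref{L-short} and (W) allow us to decrease $\xi$ by at least $c\xi$ while moving a distance at most $C\sqrt\xi$. By summing a geometric series we reach $\xi\le8g$ within distance $C\sqrt N$. Lemma~\ref{L-pinch} then takes us to some $Z_\Lambda$ within a further distance $C\sqrt g\log(g+1)$.

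It remains to connect two maximally noded points. Consider a pants graph of genus $g$ with $m$ ordinary legs and $k$ special legs, where $m>g+k+8$. If $m$ is odd, make one ordinary leg special. Pair the ordinary legs so as to minimize the total length of the paths joining them in a spanning tree. These paths share no edge, since otherwise we could shorten the pairing. As the graph is trivalent they share no vertex either.

On a path with $r$ vertices we can perform Whitehead moves on $\lfloor r/2\rfloor$ disjoint edges, each move bringing two side branches together, so as to leave a path with $\lceil r/2\rceil$ vertices. Do this on all the paths at once, and repeat. The quantity $r-1$ is at least halved each time, so the $j$th round has at most $Cm2^{-j}$ moves. By ($\ddagger$), after a total distance $C\sqrt m$ each pair of legs shares a vertex. We now regard each such pair as a single ordinary leg of a smaller graph.

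Start with $m=n$ and $k=0$, and iterate as long as $m>g+k+8$. The total distance is at most $C\sqrt n$. After $j$ steps there are $\lfloor n/2^j\rfloor$ ordinary legs and at most $j$ special ones. Each leg stands for a complete binary tree, and the list of the sizes of these trees depends only on $n$ and $j$. When the iteration stops, the graph has at most $Cu$ vertices, where $u=g+2+\log(n+1)$.

Given two initial graphs, label the legs of the two final graphs so that equal labels stand for equal trees. By the sorting theorem and ($\ddagger$), the corresponding unlabelled noded surfaces are at distance at most $C\sqrt u\log u\le C(\sqrt g\log(g+1)+\sqrt n)$.
\end{proof}

\begin{lemma}\label{L-unlabelled lower}
If $g\ge2$ then $\diam\cM_{g,[n]}\ge c\sqrt g\log g$. If $n\ge\max\{g,8\}$ then $\diam\cM_{g,[n]}\ge c\sqrt n$.
\end{lemma}

\begin{proof}
Filling in the punctures defines a surjection $\cM_{g,[n]}\to\cM_g$, whose coderivative is the inclusion of spaces of quadratic differentials. The dual Weil--Petersson norm is $(\int|q|^2/h)^{1/2}$, and by the Schwarz lemma puncturing a surface increases $h$. So the map is $1$-Lipschitz, and the first assertion follows from Theorem~\ref{T-labelled}.

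For the second, let $F(X)=\sum_\gamma(1-\ell_\gamma(X))$, where $\gamma$ ranges over the simple closed geodesics of length $\ell_\gamma<1$ which bound a twice-punctured disc. This is a locally Lipschitz function which does not depend on the labels. Pick a point $x_\gamma$ on each $\gamma$. By ($\ast\ast$) and Lemma~\ref{L-mean}, along any path we have
\[
|\partial_t\ell_\gamma|\le\ell_\gamma M(x_\gamma)\le2\rho(x_\gamma)M(x_\gamma)\le C\nu(B(x_\gamma,2)).
\]
The points $x_\gamma$ lie in different thin components and satisfy $\rho(x_\gamma)\le\sinh(1/2)$, so they are $1/2$-separated for $\delta$. By Lemma~\ref{L-geometry} and ($\ast$), the function $F$ is $C\sqrt N$-Lipschitz.

By the collar theorem, the only simple closed geodesics of length less than $1$ on $X_\Lambda$ are the cuffs. If $\Lambda$ has $\lfloor n/2\rfloor$ vertices carrying two legs, then $F(X_\Lambda)\ge\lfloor n/2\rfloor/2$. If $\Lambda$ has a spanning tree which is a path, then $F(X_\Lambda)\le1$. Graphs of both kinds exist, and $N\le3n$, so the assertion follows.
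\end{proof}

The two bounds in Lemma~\ref{L-unlabelled lower} together match Lemma~\ref{L-unlabelled upper} for all but finitely many pairs $(g,n)$. We have therefore proved the following.

\begin{theorem}\label{T-unlabelled}
For all $g$ and $n$ with $3g-3+n\ge1$,
\[
\diam\cM_{g,[n]}\asymp\sqrt g\,\log(g+1)+\sqrt n .
\]
\end{theorem}

\section{Random surfaces}\label{S-random}

In this section $n=0$. We write $\vol$ for the Weil--Petersson volume, and a random surface is one distributed according to the normalized volume on $\cM_g$. For $0<\eps<1$ let $\cM_g^\eps$ be the set of surfaces with no closed geodesic shorter than $\eps$.

\begin{lemma}\label{L-qc}
There is an absolute constant $Q>1$ such that, for every $Y\in\cM_g^\eps$, the set of surfaces which are $Q$-quasiconformally equivalent to $Y$ has volume at most $C(\eps)^g$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the set of harmonic Beltrami differentials $\mu$ on $Y$ with $\sup|\mu|<1/2$, and let $f_\mu:Y\to Y_\mu$ be the quasiconformal map with Beltrami coefficient $\mu$. By the Ahlfors--Weill theorem (see \cite[Ch.\ 6]{IT}), there is an absolute $Q>1$ such that all the surfaces in question have the form $Y_\mu$ with $\mu\in\Omega$. In the Weil--Petersson norm, $\Omega$ lies in a Euclidean ball of radius $\sqrt{\pi(g-1)}$ and dimension $6g-6$. Its volume is thus at most
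\[
\frac{(\pi^2(g-1))^{3g-3}}{(3g-3)!}\le C^g .
\]
It now suffices to show that the derivative of $\mu\mapsto Y_\mu$ has norm at most $C(\eps)$ on $\Omega$.

The derivative in the direction $\eta$ is represented by a Beltrami differential on $Y_\mu$ of modulus $(|\eta|/(1-|\mu|^2))\circ f_\mu^{-1}$. Its Weil--Petersson norm is at most its $L^2$ norm, since passing to the harmonic representative is an orthogonal projection. Take a maximal subset $\{x_i\}$ of $Y$ which is $1$-separated for the hyperbolic distance. The map $f_\mu$ lifts to a $3$-quasiconformal homeomorphism of the hyperbolic plane, so each $f_\mu(D(x_i,1))$ has area at most $C$. By Lemma~\ref{L-mean} and the Cauchy--Schwarz inequality, the squared norm of the derivative is at most
\[
C\sum_i\sup_{D(x_i,1)}|\eta|^2\le C(\eps)\sum_i\int_{D(x_i,2)}|\eta|^2\,dA\le C(\eps)\|\eta\|^2 .\qedhere
\]
\end{proof}

\begin{theorem}\label{T-volume}
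For all $X\in\bM_g$ and $R>0$,
\[
\vol\{Y\in\cM_g^\eps:\WP(X,Y)<R\}\le C(\eps)^ge^{C\sqrt gR}.
\]
\end{theorem}

\begin{proof}
After increasing $R$ by $1$ we may assume that $X\in\cM_g$. We pass from models to triangulations, in the manner of \cite{FKM}. Put $r=\eps/10$. For each $Y$ in the given set choose a maximal $r$-separated subset for the hyperbolic distance. Its closed Voronoi cells form a $C(\eps)$-cover. By Corollary~\ref{C-growth} there are at most $C(\eps)^ge^{C\sqrt gR}$ possibilities for the nerve.

Each Delaunay cell is a polygon inscribed in a circle of radius at most $r$, and its vertices are pairwise adjacent in the nerve. Adding diagonals gives a simplicial geodesic triangulation of $Y$. The nerve has at most $C(\eps)g$ vertices, of degree at most $C(\eps)$, so it determines this oriented triangulation up to $C(\eps)^g$ possibilities.

The triangles have sides at least $r$ and circumradius at most $r$, and so range over a compact family of nondegenerate triangles. Hence there is a $\theta>0$, depending only on $\eps$, such that two surfaces with the same oriented triangulation and with corresponding edge lengths within $\theta$ are $Q$-quasiconformally equivalent. One may use the map which preserves barycentric coordinates in the hyperboloid model on each triangle. Recording the edge lengths to within $\theta$ costs a further factor $C(\eps)^g$, and Lemma~\ref{L-qc} completes the proof.
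\end{proof}

\begin{corollary}\label{C-random}
There are absolute constants $c$ and $C$ such that, with probability tending to one as $g\to\infty$, two independent random surfaces $X,Y\in\cM_g$ satisfy
\[
c\sqrt g\log g\le\WP(X,Y)\le C\sqrt g\log g .
\]
The same bounds hold for the distance from $Y$ to the nearest maximally noded surface.
\end{corollary}

\begin{proof}
The upper bounds follow from Theorem~\ref{T-labelled}. For the lower bounds we use the estimate $\vol\cM_g\ge c^gg^{2g}$ of Schumacher and Trapani \cite{ST}, and Mirzakhani's theorem that $\vol(\cM_g\setminus\cM_g^\eps)\le C\eps^2\vol\cM_g$ for small $\eps$ and large $g$ \cite{Mir}.

Choose an absolute constant $a>0$ such that for $R=a\sqrt g\log g$ the bound in Theorem~\ref{T-volume} is at most $C(\eps)^gg^{g/2}$. Fix $X$. By Lemma~\ref{L-graphs}, the probability that $Y$ is at distance less than $R$ from $X$ or from some $Z_\Lambda$ is at most
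\[
C\eps^2+C(\eps)^gg^{-g/2}.
\]
This does not depend on $X$, and we conclude by letting $g\to\infty$ and then $\eps\to0$.
\end{proof}

The constants in our upper and lower bounds come from unrelated arguments and are far apart. In particular, the method does not decide whether $\diam\cM_g/(\sqrt g\log g)$ has a limit.

\end{document}
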